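\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{\bf Theorem}
\newtheorem{prop}[theo]{\bf Proposition}
\newtheorem{lemm}[theo]{\bf Lemma}
\newtheorem{coro}[theo]{\bf Corollary}

\newenvironment{dem}[1][\bf Proof]
  {\begin{trivlist}\item{\em #1:}\ }
  {\hfill$\square$\par\end{trivlist}}
\newenvironment{Rq}[1][\bf Remark]
  {\begin{trivlist}\item{\em #1:}\ }
  {\par\end{trivlist}}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\A{{\mathcal{A}}}
\def\B{{\mathcal{B}}}
\def\M{{\mathcal{M}}}
\def\Surf{{\mathcal{S}}}
\def\gl{\mathfrak{gl}}
\def\go{\longrightarrow}
\def\co{\colon\thinspace}
\def\sm{\smallsetminus}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Surfaces detect diagrams with free beads}
\author{Claude}
\date{Autonomous unpublished manuscript}

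\begin{abstract}
  Every space of diagrams with beads is a sum of quotients of one
  module, spanned by the trivalent graphs whose beads freely generate a
  free group. We prove that thickening graphs into surfaces is a split
  injection on this module, over $\ZZ$ and in every loop degree. Hence
  the hair map is injective on diagrams whose beads are part of a free
  basis, and every weight system on closed diagrams is a state sum over
  marked surfaces. The proof also gives a Solomon--Tits theorem for
  Outer space: its compactly supported cohomology is concentrated in
  the top degree, and its top locally finite cycles are sums of
  Teichm\"uller spaces.
\end{abstract}

\maketitle

\section*{Introduction}
The Kontsevich integral of a knot or a boundary link has a lift $Z^{rat}$
with values in diagrams with beads (\cite{Kr}, \cite{GaKr}). One returns
to ordinary diagrams by the hair map $H$. Two natural conjectures on these
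spaces have turned out to be false. Bar-Natan \cite{BN} conjectured that
Lie algebras give all weight systems, and Vogel \cite{Vo} found diagrams
that no semisimple Lie algebra detects. Rozansky, Garoufalidis and Kricker
conjectured that $H$ is injective (\cite[Conjecture 3.18]{Oht}), and
Patureau-Mirand \cite{PM} built an element of its kernel from Vogel's zero
divisor.

We show that both statements become true when the beads are free. Let
$\M_g$ be the $\ZZ$--module of $g$--loop diagrams whose beads identify
their fundamental group with the free group $F_g$. For any group of beads,
the space of $g$--loop diagrams is a sum of coinvariant spaces of $\M_g$
under subgroups of $\Out(F_g)$. Our results hold for all $g\ge2$.
\begin{itemize}
\item The thickening map from $\M_g$ to the free module on marked
  oriented surfaces is a split injection (Theorem \ref{T:main}).
\item The complex of all marked graphs is a resolution of $\M_g$ (Theorem
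  \ref{T:resolution}). So the whole of Kontsevich's commutative graph
  homology is group homology of $\Out(F_g)$, with coefficients in
  diagrams with beads (Corollary \ref{C:graph}).
\item The hair map is injective on the diagrams whose beads are part of a
  free basis. The $\gl_N$ weight systems already detect these diagrams
  (Theorem \ref{T:hair}).
\end{itemize}
Thus the counterexamples of Vogel and Patureau-Mirand appear only when
one passes to coinvariants.

The module $\M_g$ is, up to a sign character, the top compactly supported
cohomology of the Outer space of Culler and Vogtmann \cite{CV}. This point
of view is due to Conant and Vogtmann \cite{CoV}, and was used with twisted
coefficients in \cite{TW} and \cite{Ku}. In these terms the first two
results are an analogue of the Solomon--Tits theorem, with Teichm\"uller
spaces as apartments. The closest earlier results that we know are the
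description of the links of Outer space (\cite{Vt}, \cite{RW}) and the
theorem of Bestvina and Feighn \cite{BF}. The latter concerns a cocompact
bordification, whose compactly supported cohomology sits in degree $2g-3$,
while ours sits in degree $3g-4$. Our filtration by a norm on roses is the
one of Whitehead and Culler--Vogtmann. The new step is Proposition
\ref{P:ranked}, on trees with forbidden edges.

Knots have only one bead variable, so their diagrams never have free
beads. We do not decide whether the Kontsevich integral of a knot
determines $Z^{rat}$, nor whether it detects orientation.

\section{Diagrams, hair and surfaces}
\subsection{Classical diagrams}\label{S:trees}
A diagram is a uni-trivalent graph with a cyclic order at each trivalent
vertex. Diagrams are taken modulo the usual relations (AS) and (IHX), see
\cite{BN}.

Let $L$ be a finite set with $|L|\ge3$ and let $E$ be an abelian group. A
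\emph{weight} on $L$ is an $E$--valued function $z$ on the diagrams that
are trees with set of leaves $L$, satisfying (AS) and (IHX). A
\emph{split} is a partition $\{A,A^c\}$ of $L$ into two nonempty sets. We
name it by either side, and call it \emph{proper} if both sides have at
least two elements. Each inner edge of a tree defines a proper split.

A cyclic order $\sigma$ on $L$ defines an integral weight $z_\sigma$. It
vanishes on a tree $T$ unless all splits of $T$ are intervals of $\sigma$.
In that case $T$ can be drawn in a disc with its leaves in the order
$\sigma$, and $z_\sigma(T)=(-1)^m$, where $m$ is the number of vertices
whose cyclic order disagrees with the drawing.

Two subsets $A,B$ of a set \emph{cross} if their four \emph{corners}
$A\cap B$, $A\sm B$, $B\sm A$, $(A\cup B)^c$ are nonempty. The first and
last corners are called opposite, and so are the other two. The sets of
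pairwise non crossing proper splits of $L$ form a simplicial complex
$\Delta(L)$ of dimension $|L|-4$, whose simplices are trees. We recall (see
\cite{Vt}, \cite{RW}) that its reduced homology is concentrated in degree
$|L|-4$, and that its top cycles are identified, up to signs, with the
integral weights. The weight $z_\sigma$ is the fundamental cycle of the
sphere $S_\sigma\subset\Delta(L)$ spanned by the intervals of $\sigma$.

\subsection{Diagrams with beads}\label{S:beads}
Fix $g\ge2$ and let $F=F_g$. From now on a \emph{graph} is finite and
connected, has first Betti number $g$, and has all valences at least three.
Loops and bridges are allowed.

Beads in a group $\pi$ on a graph $\Gamma$, taken modulo the PUSH relation
of \cite{GaKr} and \cite{PM}, amount to a conjugacy class of homomorphisms
$\pi_1\Gamma\to\pi$. Let $\A_g^\pi$ be the $\QQ$--vector space of trivalent
diagrams with such beads, modulo (AS) and (IHX). The three graphs of an
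(IHX) relation are identified up to homotopy by collapsing their middle
edge.

A \emph{marking} of $\Gamma$ is a conjugacy class of isomorphisms
$\pi_1\Gamma\to F$. Let $\M_g$ be the $\ZZ$--module generated by marked
trivalent diagrams, modulo (AS) and (IHX). The group $\Out(F)$ acts on it,
and by definition
$$\A^\pi_g=\M_g\otimes_{\Out(F)}\QQ[\Hom(F,\pi)/\pi].$$
So $\A_g^\pi$ has one summand for each orbit of $\Out(F)$ in
$\Hom(F,\pi)/\pi$, namely the coinvariants of $\M_g\otimes\QQ$ under the
stabilizer. For $\pi=\ZZ$ this is the grading by bead degree of \cite{PM}.

For $\pi=F_r$, let $\A^{free}_{g,r}$ be the sum of the summands for which
$F\to F_r$ is an isomorphism onto a free factor. Equivalently, when the
beads on a spanning tree are trivial, the other $g$ beads are part of a
free basis of $F_r$. Free factors are malnormal, so these stabilizers are
trivial. Hence $\A^{free}_{g,r}$ is a sum of copies of $\M_g\otimes\QQ$,
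one for each conjugacy class of free factors of rank $g$.

\subsection{The hair map and the surface map}
Let $t_1,\dots,t_r$ be a basis of $F_r$, and let $\hat\B_r$ be the
completed space of diagrams with legs colored by $1,\dots,r$. The hair map
$H\co\A^{F_r}_g\go\hat\B_r$ sends the bead $t_i$ to the exponential of a
leg of color $i$ (see \cite{GaKr}).

A \emph{marked surface} is a compact connected oriented surface $\Sigma$
with a conjugacy class of isomorphisms $\pi_1\Sigma\to F$. It is taken up
to oriented homeomorphisms compatible with the markings. Let $\Surf_g$ be
the set of marked surfaces. A marked graph $\Gamma$, with a system $\sigma$
of cyclic orders at its vertices, thickens to a marked surface
$\Sigma(\Gamma,\sigma)$. We call $\Gamma$ a \emph{spine} of this surface.
We use three standard facts.
\begin{enumerate}
\item[(F1)] Collapsing a tree in a spine gives a spine. A spine of $\Sigma$
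  has only one system $\sigma$ that thickens to $\Sigma$, because the
  boundary curves, read as reduced loops, list all consecutive half-edges.
\item[(F2)] $\Sigma$ defines a cyclic order on the set of ends $\partial F$.
  For any spine, it is the order given by the planar structure of the
  universal cover.
\item[(F3)] $\Sigma$ is determined by the conjugacy classes in $F$ of its
  oriented boundary curves (see \cite[Section 5.7]{ZVC}).
\end{enumerate}
The surface map is the marked version of Bar-Natan's thickening \cite{BN}:
$$\Phi\co\M_g\go\ZZ[\Surf_g],\qquad
\Phi(D)=\sum_\sigma\sgn(\sigma)\,\Sigma(D,\sigma).$$
Here $\sigma$ runs over all systems of cyclic orders on $D$, and
$\sgn(\sigma)$ is $-1$ to the number of vertices where $\sigma$ differs
from the given order. We write $z_\Sigma(D)$ for the coefficient of
$\Sigma$ in $\Phi(D)$.

\section{Trees with forbidden edges}
We show that a weight which vanishes on certain edges is a combination of
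weights $z_\sigma$ which avoid these edges. This is false for an arbitrary
family of edges (see \cite{BCS}). We first treat families defined by an
ordering of the leaves.

\subsection{Ordered leaves}
Let $L$ be totally ordered, with largest element $o$, and put
$X=L\sm\{o\}$. We name each split by its side $B\subset X$, and write
$h(B)$ for the largest element of $B$. A \emph{slack} is a real function
$s$ on the nonempty subsets of $X$ such that:
\begin{enumerate}
\item[(N)] $s(B)\ge0$ if $|B|=1$ or $B=X$;
\item[(S)] $s(B\cap B')+s(B\cup B')\le s(B)+s(B')$ if $h(B)\in B'$;
\item[(P)] $s(B\sm B')+s(B'\sm B)\le s(B)+s(B')$ if $h(B)\notin B'$ and
  $h(B')\notin B$.
\end{enumerate}
A split is \emph{bad} if $s(B)<0$, and \emph{good} otherwise. A weight is
\emph{regular} if it vanishes on all trees with a bad split. A cyclic order
is \emph{good} if all its intervals are good. In that case $z_\sigma$ is
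regular.

\begin{prop}\label{P:ranked}
  For any slack, every regular weight is a sum $\sum a_\sigma z_\sigma$
  with $a_\sigma\in E$, taken over good cyclic orders.
\end{prop}
\begin{dem}
  We use induction on $|L|$. The case $|L|=3$ is clear, so let $|L|\ge4$.
  Let $y$ be the smallest leaf, and put $L'=L\sm\{y\}$ and
  $X'=X\sm\{y\}$. We write $By$ for $B\cup\{y\}$.

  For a tree $T$ on $L'$ and $k\in L'$, let $T^k$ be obtained by attaching
  $y$ to the leg $k$, with cyclic order $(y,k,\text{rest})$. Put
  $z^k(T)=z(T^k)$. This is a weight on $L'$. By (IHX), the $z^k$ determine
  $z$, and
  \begin{equation}\label{E:sum}
    \sum_{k\in L'}z^k=0.
  \end{equation}
  Let $z\ne0$ be regular, and let $j$ be the smallest leaf with
  $z^j\neq0$. By \eqref{E:sum}, $j\ne o$. We will subtract from $z$ a
  combination of good $z_\sigma$ so as to cancel $z^j$, without changing
  the $z^k$ for $k<j$. Repeating this operation proves the proposition.

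  \smallskip\noindent\emph{Step 1: a slack on $L'$.}
  Define the \emph{lifts} of a nonempty set $B\subset X'$ to be
  $$B\ \text{ if }j\notin B,\qquad By\ \text{ if }j\in B,\ h(B)\ne j,\qquad
  \text{both }B\text{ and }By\ \text{ if }h(B)=j.$$
  A lift of $B$ has largest element $h(B)$. Let $s'(B)$ be the minimum of
  $s$ on the lifts of $B$. We check that $s'$ is a slack. Let $\tilde B$
  and $\tilde B'$ be lifts of $B$ and $B'$ that realize the minima.

  For (S), let $h(B)\in B'$, so that $h(B\cap B')=h(B)\le h(B')$. It is
  enough to see that $\tilde B\cap\tilde B'$ and $\tilde B\cup\tilde B'$
  are lifts of $B\cap B'$ and $B\cup B'$. If $j$ is missing from the
  intersection or from the union, then so is $y$. If $j\in B\cap B'$ and
  $h(B)\ne j$, both lifts contain $y$. Finally let $j\in B\cup B'$ and
  $h(B')\ne j$. If $j\in B'$, then $y\in\tilde B'$. Otherwise $j\in B$ and
  $j\ne h(B)$, so $y\in\tilde B$.

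  For (P), it is enough by symmetry to see that $\tilde B\sm\tilde B'$ is
  a lift of $B\sm B'$. This is clear if $j\notin B$. If $j\in B\cap B'$,
  then $j$ is neither $h(B)$ nor $h(B')$, so both lifts contain $y$ and
  their difference does not. If $j\in B\sm B'$, then $y\notin\tilde B'$
  and $h(B\sm B')=h(B)$, which gives the claim.

  For (N), the split $\{j,y\}$ is good because $z^j\ne0$. If $h(X')=j$,
  then $z^o=-z^j\ne0$, so the split $X'=L\sm\{y,o\}$ is good too. The
  other cases follow from (N) for $s$.

  \smallskip\noindent\emph{Step 2: $z^j$ is regular for $s'$.}
  Let $T$ be a tree on $L'$ with a proper split $B$ such that $s'(B)<0$.
  If $j\notin B$, then $T^j$ has the bad split $B$. If $j\in B$ and
  $s(By)<0$, then $T^j$ has the bad split $By$. In the remaining case,
  $h(B)=j$ and $s(B)<0$. Then $z^k(T)=0$ for $k\notin B$, because $T^k$
  has the split $B$. Also $z^k=0$ for $k\in B\sm\{j\}$, because $k<j$. So
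  \eqref{E:sum} gives $z^j(T)=0$.

  By induction, $z^j=\sum a_\sigma z_\sigma$, where the $\sigma$ are
  cyclic orders on $L'$ that are good for $s'$.

  \smallskip\noindent\emph{Step 3: sliding $y$.}
  Fix such a $\sigma$. Cut it at $o$ and write $X'$ on a line, with $o$ at
  both ends. An interval now means an interval of this line inside $X'$.
  Let $k_-$ and $k_+$ be the nearest leaves larger than $j$, on the left
  and on the right of $j$. They may equal $o$. The gaps between $k_-$ and
  $j$ form the \emph{left stretch}, and those between $j$ and $k_+$ form
  the \emph{right stretch}.

  We claim that for one of the two stretches, inserting $y$ into any of
  its gaps gives a cyclic order that is good for $s$.

  Since $\sigma$ is good for $s'$, its intervals satisfy
  \begin{equation}\label{E:good}
    s(B)\ge0\ \text{ if $j\notin B$ or $h(B)=j$},\qquad
    s(By)\ge0\ \text{ if $j\in B$}.
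  \end{equation}
  So there are two kinds of obstacles.
  \begin{enumerate}
  \item[(I)] An interval $B$ with $s(B)<0$. It contains $j$ and a leaf
    larger than $j$, and $y$ must be inserted strictly inside it. It
    blocks the left stretch exactly when $k_-\notin B$, and then
    $k_+\in B$.
  \item[(II)] An interval $B$ with $s(By)<0$. It does not contain $j$, and
    $y$ must not be inserted inside it or next to it. It blocks the left
    stretch exactly when it contains a leaf of $[k_-,j)$.
  \end{enumerate}
  The right stretch is treated symmetrically. Suppose that $B_1$ blocks
  the left stretch and $B_2$ blocks the right one.

  If both have type (I), then $B_1\cap B_2$ lies strictly between $k_-$
  and $k_+$, so it contains neither $h(B_1)$ nor $h(B_2)$. By (P),
  $s(B_1\sm B_2)+s(B_2\sm B_1)<0$. Both differences are intervals without
  $j$, which contradicts \eqref{E:good}.

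  If both have type (II), they lie on opposite sides of $j$. Then (P) for
  $B_1y$ and $B_2y$ gives $s(B_1)+s(B_2)<0$, which contradicts
  \eqref{E:good}.

  In the mixed case we may assume that $B_1$ has type (II) and $B_2$ has
  type (I). Then $B_2$ contains $[k_-,j]$ but not $k_+$, so $h(B_2)$ is at
  $k_-$ or to its left. The interval $B_1$ meets $[k_-,j)$. Either it is
  contained in $B_2$, or it extends beyond the left end of $B_2$ and
  contains $h(B_2)$. In both cases (S) applies to $B_1y$ and $B_2$, in one
  order or the other, and gives
  $$s(B_1\cap B_2)+s((B_1\cup B_2)y)<0.$$
  But $B_1\cap B_2$ is an interval without $j$, and $B_1\cup B_2$ is an
  interval containing $j$. This contradicts \eqref{E:good} and proves the
  claim.

  Inserting $y$ between two consecutive leaves $k',k$ gives a cyclic order
  whose weight has components $z_\sigma$ at $k$, $-z_\sigma$ at $k'$, and
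  zero elsewhere. The sum over the gaps of the free stretch telescopes.
  Up to sign, it is a weight $\zeta_\sigma$ with $\zeta_\sigma^j=z_\sigma$,
  whose only other nonzero component is at $k_-$ or $k_+$. These leaves
  are larger than $j$, so $\sum a_\sigma\zeta_\sigma$ is the required
  combination.
\end{dem}

\subsection{Cuts and thresholds}
A \emph{cut function} on the subsets of a set gives the total mass of a
fixed family of weighted pairs that have exactly one point in the subset.
The masses are non negative. Counting pairs gives, for all $A$ and $B$,
\begin{equation}\label{E:cut}
  \begin{aligned}
    f(A\cap B)+f(A\cup B)&\le f(A)+f(B),\\
    f(A\sm B)+f(B\sm A)&\le f(A)+f(B).
  \end{aligned}
\end{equation}
A function $\tau$ on subsets is \emph{ultrametric} if $\tau(A^c)=\tau(A)$
and $\tau(A\sqcup B)\le\max(\tau(A),\tau(B))$. The next lemma is the usual
uncrossing argument of network design (see \cite{GG}).

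\begin{lemm}\label{L:uncross}
  Let $s=f-\tau$, with $f$ a cut function and $\tau$ ultrametric. Suppose
  that $A$ and $B$ cross, that $s(A)=0$, and that $s\ge0$ on the four
  corners. Then $s(B)\ge0$.
\end{lemm}
\begin{dem}
  By \eqref{E:cut}, it is enough to find opposite corners $Q,Q'$ with
  $\tau(Q)+\tau(Q')\ge\tau(A)+\tau(B)$. This statement is symmetric in $A$
  and $B$, so assume $\tau(A)\ge\tau(B)$. Each side of $A$ contains a
  corner with $\tau\ge\tau(A)$. If these two corners are opposite, we are
  done. Otherwise they form one side of $B$. The other side of $B$
  contains a corner with $\tau\ge\tau(B)$, and it is opposite to one of
  them.
\end{dem}

Now let $f$ be a cut function on $L$, and choose \emph{thresholds}
$0\le\theta_{ab}\le\min(f(a),f(b))$ for the pairs of leaves. The function
$$\tau(A)=\max\{\theta_{ab}:a\in A,\ b\notin A\}$$
is ultrametric. Call a split bad if $f(A)<\tau(A)$, and define regular
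weights and good cyclic orders as before. Single leaves are good. Let
$\Delta^+\subset\Delta(L)$ be the subcomplex spanned by the good proper
splits.

\begin{prop}\label{P:local}
  \begin{enumerate}
  \item Every regular weight is a sum $\sum a_\sigma z_\sigma$ with
    $a_\sigma\in E$, taken over good cyclic orders.
  \item The reduced integral homology of $\Delta^+$ is concentrated in
    degree $|L|-4$.
  \end{enumerate}
\end{prop}
\begin{dem}
  We use induction on $|L|$, the case $|L|=3$ being clear. Adding small
  generic masses to all pairs does not change the bad splits. So we may
  assume that $f$ takes distinct values on distinct proper splits.

  Raise the thresholds continuously, one at a time, first from $0$ to
  their given values, then to the maximal values $\min(f(a),f(b))$. The
  proper splits that become bad do so one at a time. Consider the moment
  when a split $A$ is about to become bad, so that $f(A)=\tau(A)$.

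  Let $L_1=A\cup\{*\}$ and $L_2=A^c\cup\{*\}$ be obtained by contracting
  the other side to a leaf. Both inherit a cut function. They also inherit
  thresholds: $\theta_{c*}$ is the maximum of the $\theta_{cd}$ over the
  contracted leaves $d$. It is at most $\tau(A)=f(*)$ and at most $f(c)$.
  A subset of $A$ is good in $L_1$ exactly when it is good in $L$, and
  similarly for $L_2$.

  Let $\sigma_1$ and $\sigma_2$ be good cyclic orders on $L_1$ and $L_2$.
  Glue them at $*$ into a cyclic order $\sigma$ on $L$. \emph{Then
  $\sigma$ is good.} Indeed, an interval of $\sigma$ that does not cross
  $A$ is a split of $\sigma_1$ or $\sigma_2$ into intervals. If it crosses
  $A$, its four corners are such intervals, and Lemma \ref{L:uncross}
  applies.

  (1) Restrict a regular weight $z$ to the trees that have the split $A$.
  We get a function of two trees, which is a regular weight in each of
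  them. By induction, applied once in each variable, it is a combination
  of products $z_{\sigma_1}z_{\sigma_2}$ with $\sigma_1,\sigma_2$ good.
  Such a product is the restriction of $z_\sigma$. So, after subtracting
  good $z_\sigma$, the weight $z$ stays regular when $A$ becomes bad.
  Orders that are good for larger thresholds are good for smaller ones.
  Hence it is enough to prove (1) for the maximal thresholds.

  In that case, order $L$ by increasing values of $f$. For $B\subset X$ we
  have $\tau(B)=f(h(B))$. The function $s(B)=f(B)-f(h(B))$ satisfies (S)
  and (P) by \eqref{E:cut}, and (N) because $f(X)=f(o)$ is maximal. So
  Proposition \ref{P:ranked} applies.

  (2) For zero thresholds, $\Delta^+=\Delta(L)$ and the statement is known.
  When $A$ becomes bad, we delete the vertex $A$. Its link is the join of
  the complexes $\Delta^+$ of $L_1$ and $L_2$. By induction, the reduced
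  homology of the link is concentrated in degree $|L|-5$, and is generated
  by the spheres $S_{\sigma_1}*S_{\sigma_2}$ with $\sigma_1,\sigma_2$
  good. Such a sphere is the link of $A$ in $S_\sigma\subset\Delta^+$. So
  the map
  $\tilde H_{|L|-4}(\Delta^+)\go\tilde H_{|L|-5}(\mathrm{link})$ is onto.
  By the Mayer--Vietoris sequence, the homology is still concentrated in
  degree $|L|-4$ after the deletion.
\end{dem}

\section{A filtration on diagrams with free beads}
Choose a representative $w$ of each non trivial conjugacy class of $F$.
The \emph{lines} of $w$ are the ordered pairs $(uw^{-\infty},uw^{\infty})$
of ends, indexed by $u\in F/\langle w\rangle$. For a clopen set
$U\subset\partial F$, let $n_w^+(U)$ and $n_w^-(U)$ be the numbers of lines
of $w$ that enter and leave $U$. Take numbers $\varepsilon_w>0$ with
$\sum\varepsilon_w|w|<\infty$, and put
$$\|U\|=\sum_w\varepsilon_w\bigl(n_w^+(U)+n_w^-(U)\bigr),\qquad
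[U](w)=n_w^+(U)-n_w^-(U).$$
The first is a cut function, and the second is additive in $U$.

An oriented edge of the universal cover of a marked graph defines a
\emph{branch}, the set $U$ of the ends that lie beyond it. Let $e$ be its
image in the graph. Then $n_w^+(U)+n_w^-(U)$ is the number of times that
the reduced loop $w$ runs through $e$, and $[U]\in H^1(F,\ZZ)$ is the class
of the cochain dual to $e$. We write $\|e\|=\|U\|$ and $[e]=[U]$.
Collapsing other edges does not change them. Every clopen set is a finite
disjoint union of branches, so $\|U\|$ is always finite and $[U]$ is always
a cohomology class.

A \emph{rose} is a marked graph with one vertex. Its norm $\|\rho\|$ is the
sum of the norms of its $g$ petals. A marked metric graph is determined by
the lengths of its reduced loops \cite{CM}. So, by avoiding countably many
hyperplanes, we can choose the $\varepsilon_w$ such that
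\begin{itemize}
\item distinct edges of a marked graph have distinct norms;
\item distinct roses have distinct norms.
\end{itemize}

As in \cite{CV}, only finitely many roses have norm below a given bound.
Indeed, such a bound controls the translation lengths of the $u_i$ and the
$u_iu_k$, for a fixed basis $(u_i)$ of $F$, on the universal cover of the
rose. The axes of the $u_i$ are then pairwise at bounded distance, so some
vertex is at bounded distance from all of them. Thus the $u_i$ are words of
bounded length in the petals. We can therefore list the roses as
$\rho_1,\rho_2,\dots$ by increasing norm.

The \emph{level} of a marked graph is the least $n$ such that collapsing a
spanning tree gives $\rho_n$. Splitting a vertex does not increase the
level.

Let $\rho$ be a rose and $L$ its set of $2g$ half-edges. Replacing the
vertex of $\rho$ by a tree with leaves $L$ gives a marked graph, called a
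\emph{blow-up} of $\rho$. Identify $L$ with the set of branches at one
vertex of the universal cover. For $A\subset L$, let $f(A)$ be the norm of
the union of the branches in $A$. This is the cut function of a weighted
Whitehead graph, and an inner edge with split $A$ has norm $f(A)$. Give the
threshold $\|e\|$ to the two halves of each petal $e$, and the threshold
$0$ to all other pairs. We are now in the setting of Proposition
\ref{P:local}, and we write $\Delta^+(\rho)$ for the complex of good
splits.

\begin{lemm}\label{L:level}
  The marked graphs of level $n$ correspond bijectively to the simplices of
  $\Delta^+(\rho_n)$, including the empty simplex. A blow-up of $\rho_n$
  with a bad split has level less than $n$.
\end{lemm}
\begin{dem}
  The level is reached by collapsing the spanning tree of largest total
  norm. This tree is unique, since the edges have distinct norms. A
  spanning tree has largest norm if and only if it cannot be improved by
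  exchanging one edge. In a blow-up, an inner edge $A$ can be exchanged
  with a petal $e$ exactly when $A$ separates the two halves of $e$. So an
  improvement exists exactly when some split is bad. Finally, a marked
  graph has no non trivial automorphism compatible with its marking, so
  distinct trees give distinct pairs (marked graph, spanning tree).
\end{dem}

\begin{lemm}\label{L:surface}
  Let $\sigma$ be a good cyclic order for the rose $\rho=\rho_n$. Then
  every spine of $\Sigma=\Sigma(\rho,\sigma)$ has level at least $n$.
\end{lemm}
\begin{dem}
  Let $e_1,\dots,e_g$ be the petals of $\rho$, let $x_1,\dots,x_g$ be the
  corresponding basis of $F$, and let $\tilde\rho$ be the universal cover.
  For a clopen set $U$ put
  $$\tau(U)=\max\{\|e_i\|:[U](x_i)\neq0\},$$
  with $\tau(U)=0$ if $[U]=0$. This function is ultrametric. On unions of
  branches at one vertex of $\tilde\rho$, it agrees with the function
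  $\tau$ given by the thresholds. We claim that
  \begin{equation}\label{E:interval}
    \|U\|\ge\tau(U)
  \end{equation}
  for every nonempty clopen interval $U\ne\partial F$ of the cyclic order
  (F2). We use induction on the number of edges of $\tilde\rho$ whose
  branches cross $U$. This number is finite because $U$ is clopen.

  Suppose that no edge crosses $U$. Then each edge has a \emph{pure} side,
  contained in $U$ or in $U^c$. If both sides of an edge are pure, $U$ is
  a branch. Otherwise, orient each edge away from its pure side. An
  oriented path cannot backtrack, and it cannot be infinite because $U$ is
  clopen. So there is a vertex at which all branches are pure. In both
  cases, $U$ is a union of branches at one vertex. These branches form an
  interval of $\sigma$, and \eqref{E:interval} holds because $\sigma$ is
  good.

  Suppose now that a branch $V$ of $\tilde\rho$ crosses $U$. It is an
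  interval with $\|V\|=\tau(V)$, and the four corners are clopen
  intervals. No two branches of $\tilde\rho$ cross, so a branch that
  crosses a corner also crosses $U$. Moreover $V$ crosses no corner. Hence
  the corners satisfy \eqref{E:interval} by induction, and so does $U$ by
  Lemma \ref{L:uncross}.

  Let $\Gamma$ be a spine of $\Sigma$, and let $e'_1,\dots,e'_g$ be the
  edges outside a spanning tree. Their classes form a basis of
  $H^1(F,\ZZ)$, so the matrix $([e'_k](x_i))$ has nonzero determinant.
  After reordering, $[e'_i](x_i)\ne0$ for all $i$. The branches of
  $\Gamma$ are intervals by (F2), so \eqref{E:interval} gives
  $\|e_i'\|\ge\|e_i\|$. Thus every rose obtained from $\Gamma$ has norm at
  least $\|\rho\|$.
\end{dem}

\section{Injectivity of the surface map}
\begin{theo}\label{T:main}
  Let $g\ge2$. For every abelian group $E$ and every homomorphism
  $W\co\M_g\go E$, there is a function $\varphi\co\Surf_g\go E$ such that
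  $$W(D)=\sum_\sigma\sgn(\sigma)\,\varphi(\Sigma(D,\sigma))$$
  for all marked diagrams $D$. Thus $\Phi\co\M_g\go\ZZ[\Surf_g]$ is a split
  injection of abelian groups, and $\M_g$ is free.
\end{theo}
\begin{dem}
  Put $W_1=W$, and suppose that $W_n$ vanishes on the diagrams of level
  less than $n$. Its values on the trivalent blow-ups of $\rho_n$ form a
  weight, which is regular by Lemma \ref{L:level}. By Proposition
  \ref{P:local}, this weight is a sum $\sum a_\sigma z_\sigma$ over good
  cyclic orders.

  By (F1), the restriction of $z_{\Sigma(\rho_n,\sigma)}$ to these
  blow-ups is $z_\sigma$. By Lemma \ref{L:surface},
  $z_{\Sigma(\rho_n,\sigma)}$ vanishes on the diagrams of level less than
  $n$. Hence
  $$W_{n+1}=W_n-\sum_\sigma a_\sigma\, z_{\Sigma(\rho_n,\sigma)}$$
  vanishes on the diagrams of level at most $n$.

  The surfaces used at step $n$ are distinct by (F1), and the least level
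  of their spines is $n$. So no surface is used twice. Put
  $\varphi(\Sigma(\rho_n,\sigma))=a_\sigma$, and $\varphi=0$ on the unused
  surfaces. A diagram of level $n$ is not a spine of any surface used
  after step $n$, so the formula holds. Taking for $W$ the identity of
  $\M_g$ gives a left inverse of $\Phi$.
\end{dem}

\begin{Rq}
  Forgetting the marking, the theorem applies to every weight system on
  closed connected diagrams, with any coefficients. This includes the
  weight systems of $E_8$ and of $\mathfrak D_{2,1,\alpha}$. The function
  $\varphi$ cannot always be chosen independent of the marking. The
  invariant functions give only the coefficients of the $\gl_N$ weight
  system, and these vanish on the closed diagram made from Vogel's zero
  divisor (see \cite{Vo}, \cite{PM}).
\end{Rq}

Let $C_j$ be the free abelian group on the marked graphs with $3g-3-j$
edges. Each graph is oriented by an ordering of its edges, up to even
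permutations. The sum of all vertex splittings defines a differential
$C_j\to C_{j-1}$. Outer space $CV_g$ has one open simplex for each marked
graph, and $C_*$ is its compactly supported cochain complex, with $C_j$ in
degree $3g-4-j$. The comparison of orientations in \cite{CoV} gives
$H_0(C_*)\simeq\M_g\otimes\det$, where $\det$ is the determinant of
$H_1(F,\ZZ)$.

\begin{theo}\label{T:resolution}
  The complex $C_*$ is a resolution of $\M_g\otimes\det$. Equivalently,
  $$H_c^i(CV_g,\ZZ)=0\ \text{ for }i\ne3g-4,\qquad
  H_c^{3g-4}(CV_g,\ZZ)\simeq\M_g\otimes\det.$$
\end{theo}
\begin{dem}
  The graphs of level at most $n$ span a subcomplex $C^{(n)}$, and $C_*$
  is the union of these subcomplexes. By Lemma \ref{L:level},
  $C^{(n)}/C^{(n-1)}$ is the augmented cochain complex of
  $\Delta^+(\rho_n)$, with the simplices of dimension $2g-4-j$ in degree
  $j$. By Proposition \ref{P:local} and the universal coefficient theorem,
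  its homology vanishes for $j>0$. The same follows for each $C^{(n)}$ by
  induction, and then for $C_*$.
\end{dem}

\begin{Rq}
  The metric spines of a marked surface $\Sigma$ form a properly embedded
  cell of dimension $3g-4$ in $CV_g$. It is the product of the
  Teichm\"uller space of the punctured surface with an open simplex (see
  \cite{Ha}), and its fundamental cycle is $z_\Sigma$. So Theorem
  \ref{T:main} says that every top dimensional locally finite cycle of
  $CV_g$ is a locally finite combination of these cells.
\end{Rq}

\begin{coro}\label{C:graph}
  For every rational representation $V$ of $\Out(F_g)$ and every $j$,
  $$H_j(C_*\otimes_{\Out(F_g)}V)\simeq
  H_j(\Out(F_g);\M_g\otimes\det\otimes V).$$
\end{coro}
\begin{dem}
  The stabilizer of a marked graph is finite. So $C_*\otimes\QQ$ is a
  projective resolution over $\QQ[\Out(F_g)]$.
\end{dem}

For $V=\QQ$ and $V=\det$, the left side is the $g$--loop homology of the
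two commutative graph complexes of Kontsevich (see \cite{CoV}). Other
representations give the decorated complexes that compute hairy graph
homology in \cite{TW}. All of these groups are therefore determined by the
relations (AS) and (IHX) on trivalent diagrams with free beads, together
with the action of $\Out(F_g)$.

\section{Injectivity of $H$ for free beads}
\begin{theo}\label{T:hair}
  Let $2\le g\le r$ and let $D\in\A^{free}_{g,r}$ be nonzero. Then the
  $\gl_N$ weight system does not vanish on $H(D)$ for some $N$. Thus $H$
  is injective on $\A^{free}_{g,r}$.
\end{theo}
\begin{dem}
  Apply $\Phi$ to each summand of $\A^{free}_{g,r}$ (Section
  \ref{S:beads}). By Theorem \ref{T:main} we get a nonzero finite sum
  $\sum c_\Sigma\Sigma$. Here $\Sigma$ runs over surfaces marked by free
  factors $G\subset F_r$ of rank $g$, with one $G$ in each conjugacy
  class. Let $\partial\Sigma$ be the multiset of conjugacy classes in
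  $F_r$ of the oriented boundary curves.

  We first show that $\partial\Sigma$ determines $G$ and $\Sigma$. In a
  rose that is a spine of $\Sigma$, the Whitehead graph of the boundary
  words is a circle. It is connected and has no cut vertex. By Whitehead's
  lemma (see \cite{St}), $G$ has no non trivial free splitting in which
  all these words are elliptic. Suppose that
  $\partial\Sigma=\partial\Sigma'$, with $\Sigma'$ marked by $G'$. The
  group $F_r$ acts on a tree with trivial edge stabilizers, whose vertex
  stabilizers are the conjugates of $G'$. The boundary words of $\Sigma$
  are elliptic in this tree, so $G$ fixes a vertex and is conjugate into
  $G'$. By symmetry and malnormality, $G$ and $G'$ are conjugate, hence
  equal. By malnormality again, $\Sigma$ and $\Sigma'$ have the same
  boundary classes in $G$. So $\Sigma=\Sigma'$ by (F3).

  Now evaluate the $\gl_N$ weight system on $H(D)$, with a matrix $X_i$ on
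  the legs of color $i$. The bead $t_i$ becomes conjugation by $e^{X_i}$.
  The usual state sum (\cite[Section 6]{BN}) shows that the result is the
  Taylor series of
  $$P(t_1,\dots,t_r)=\sum_\Sigma c_\Sigma\prod_{b\in\partial\Sigma}\tr(b),
  \qquad t_i=e^{X_i}.$$
  If this series vanishes for all $N$, then $P$ vanishes on every finite
  dimensional complex representation of $F_r$.

  Let $b_1,\dots,b_m$ be the distinct conjugacy classes that occur. By the
  first part, $P$ is a nonzero polynomial in $\tr(b_1),\dots,\tr(b_m)$.
  Free groups are conjugacy separable (\cite[Proposition I.4.8]{LS}), so
  the $b_i$ stay distinct in some finite quotient. The representations of
  this quotient give vectors $(\tr(b_i))_i$ that span $\CC^m$ and are
  closed under addition. These vectors are Zariski dense in $\CC^m$, so
  $P$ does not vanish on all of them.
\end{dem}

\begin{Rq}
  The kernel element of \cite{PM} lies in summands with infinite
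  stabilizers, those of the zero class and of a primitive class in
  $H^1(F,\ZZ)$. We do not know whether $H$ is injective on the sum of all
  the summands for which $F\to F_r$ is injective. The proof above does not
  extend directly, because the boundary words need not determine the
  surface there.
\end{Rq}

\end{document}
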